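# A canonical continuous symmetrization and the complex Brascamp–Lieb–Luttinger inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a rescaled Hele-Shaw flow is a continuous $(k,n)$-Steiner symmetrization for every $1\le k\le n$, and that every Rogers–Brascamp–Lieb–Luttinger functional is monotone along it. The flow is a semigroup, respects rotations, and is given at each time by an obstacle problem. The proof rests on a new divergence identity and uses no reflections. It therefore also works for complex coefficients, where Steiner symmetrization fails, and proves the Brascamp–Lieb–Luttinger inequality over $\mathbb C$. As an application we prove the Saroglou–Wannerer conjecture on affine quermassintegrals for complex lines, including its equality case.

## 1. Introduction

### Previous results

Pólya and Szegő [PS, Note B] asked for a continuous deformation of a set into its symmetrization along which volume is constant and perimeter, capacity and inner radius are monotone. When the symmetrized slices have dimension $k=1$, such deformations were constructed for general sets by Solynin (see [So]) and by Brock [Br].

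For $k\ge2$, and in particular for deformation into a ball, the known constructions concatenate infinitely many one-dimensional flows in chosen directions [So, §9], [Ch], [Bu]. The resulting paths are not semigroups and do not commute with rotations. Christ [Ch] notes that his is not canonical.

The central inequality of the subject is due to Rogers [R] and Brascamp, Lieb and Luttinger [BLL]. For **real** coefficients $b_{ja}$ it states that

$$\int\prod_{j=1}^M f_j\Big(\sum_{a=1}^m b_{ja}x_a\Big)dx\le\int\prod_{j=1}^M f_j^*\Big(\sum_{a=1}^m b_{ja}x_a\Big)dx. \tag{1}$$

It contains Riesz's inequality. Its proof combines the Brunn–Minkowski inequality with iterated Steiner symmetrization. Later refinements and extensions, such as [CO] and [H], also concern real coefficients.

That method fails for complex coefficients. Consider $\int_{\mathbb C}1_{A_1}(z)1_{A_2}(e^{i\pi/4}z)$, where $A_1$ is a centered, noncircular, axis-parallel ellipse and $A_2=e^{i\pi/4}A_1$. Vertical Steiner symmetrization strictly decreases this integral.

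Saroglou and Wannerer [SW] met the same obstruction. They conjectured complex and quaternionic versions of the Milman–Yehudayoff inequalities [MY] for affine quermassintegrals. They verified the case of projections onto lines when the body is the unit ball of a complex or quaternionic norm. For general convex bodies they list even the weaker inequality for the mean projection volume as open.

### The flow

Let $A\subset\mathbb R^k$ be a bounded Borel set and let $\kappa>1$. There is a unique compactly supported $w=w_{\kappa,A}\ge0$, lying in $W^{2,p}$ for all $p<\infty$, such that

$$\Delta w=1_{\{w>0\}}-\kappa1_A. \tag{2}$$

Put $G_\kappa A=\{w>0\}$ and $G_1A=A$. This is the partial balayage of $\kappa1_A$ [GS].

Write $V=\mathbb R^n=V'\times V''$ with $\dim V''=k$. For a bounded Borel set $A\subset V$ with slices $A_{x'}\subset V''$, define

$$T_tA=\{(x',y):\ y\in e^{-t}G_{e^{kt}}(A_{x'})\},\qquad 0\le t<\infty .$$

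For $A$ of finite measure put $T_tA=\bigcup_RT_t(A\cap B_R)$. Let $T_\infty A=A^*$ be the $(k,n)$-Steiner symmetrization, which replaces each slice by the centered ball of the same measure.

Call a Borel function $f\ge0$ *admissible* if $|\{f>s\}|<\infty$ for all $s>0$. Define $f^t$ almost everywhere by $\{f^t>s\}=T_t\{f>s\}$, and put $f^*=f^\infty$. For $a=(a',a'')\in V$ write $a_t=(a',e^{-t}a'')$.

Section 2 shows that $(T_t)$ is a semigroup of rearrangements which commutes with $O(n-k)\times O(k)$ and joins $A$ continuously to $A^*$. For $k=1$, intervals slide towards the origin and merge when they meet, so we recover Brock's flow. For $k=n$, the boundary formally moves with normal velocity $|\nabla u|-x\cdot\nu$, where $-\Delta u=n$ in the set and $u=0$ on its boundary.

This evolution is known from crowd motion [AKY] and, before rescaling, from tumor growth [MPQ]. Its velocity field was used in [GPSY] to prove symmetry of vortex patches. What is new here is the following monotonicity theorem and its consequences.

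### Results

Let $\mathbb F$ be $\mathbb R$ or $\mathbb C$. If $\mathbb F=\mathbb C$, assume that $V'$ and $V''$ are complex Hermitian spaces. Let $b$ be an $M\times m$ matrix over $\mathbb F$ with nonzero rows $b_j$. Put

$$L_jx=\sum_{a=1}^mb_{ja}x_a\quad(x\in V^m),\qquad \Lambda(f_1,\dots,f_M)=\int_{V^m}\prod_{j=1}^Mf_j(L_jx)\,dx .$$

**Theorem A.** *For all admissible $f_1,\dots,f_M$, the function $t\mapsto\Lambda(f_1^t,\dots,f_M^t)$ is nondecreasing on $[0,\infty]$. In particular, (1) holds for functions on $\mathbb C^d$ and complex coefficients $b_{ja}$.*

For example, fix a pattern $z_1,\dots,z_M\in\mathbb C$. Among planar sets $A$ of given area, the disc maximizes the measure of the set of similar copies

$$\{(\alpha,\beta)\in\mathbb C^2:\ \alpha+\beta z_j\in A\text{ for all }j\}.$$

A linear change of variables and a rescaling of the rows reduce this to the real theorem only when the $z_j$ lie on a line or a circle.

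Theorem A gives all the monotonicity properties that Pólya and Szegő asked for, for every $k$.

**Corollary B.** *Let $\Omega,\Omega'\subset\mathbb R^n$ be bounded and open, and write $\Omega_t=T_t\Omega$ for $0\le t<\infty$.*

1. *Up to null sets, $T_t\Omega+T_t\Omega'\subset T_t(\Omega+\Omega')$. If $\Omega$ is convex, then $\overline{\Omega_t}$ is convex and differs from $\Omega_t$ by a null set.*
2. *For $0\le f\in W^{1,p}(\mathbb R^n)$ with $1<p<\infty$, the norm $\|\nabla f^t\|_p$ is nonincreasing. So is the total variation of $f^t$ for $0\le f\in BV(\mathbb R^n)$, and so is the De Giorgi perimeter of $\Omega_t$.*
3. *The first Dirichlet eigenvalue of $\Omega_t$ is nonincreasing. Its torsional rigidity and Dirichlet heat trace are nondecreasing.*
4. *The capacity of $\overline{\Omega_t}$ (logarithmic if $n=2$, Newtonian if $n\ge3$) is nonincreasing. If $n=2$ and $a\in\Omega$, the inner radius $r(\Omega_t,a_t)$ is nondecreasing.*

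The complex case of Theorem A settles the conjecture of [SW] for complex lines. Let $P_E$ be the orthogonal projection onto a complex line $E\subset\mathbb C^m$, and let $dE$ be the unitarily invariant probability measure on such lines.

**Theorem C.** *Let $m\ge2$. Every compact $K\subset\mathbb C^m$ of positive volume satisfies*

$$|K|\int|P_EK|^{-m}\,dE\le\frac1{m!}.$$

*For convex $K$, equality holds if and only if $K$ is a complex ellipsoid, that is, a complex affine image of a ball.*

By Jensen's inequality we also obtain the sharp isoperimetric inequality

$$\int|P_EK|\,dE\ge(m!\,|K|)^{1/m}.$$

## 2. Basic properties of the flow

The facts about $G_\kappa$ in this section are standard. We include the short proofs.

For $A=B_R$, equation (2) has an explicit radial solution with $\{w>0\}=B_{\kappa^{1/k}R}$. For $A\subset B_R$, minimize

$$\int\tfrac12|\nabla w|^2+(1-\kappa1_A)w$$

over nonnegative $w\in H_0^1(B_{R'})$, where $R'>\kappa^{1/k}R$. By the theory of the obstacle problem [KS, Chapters II and IV], the minimizer lies in $W^{2,p}$ for all $p<\infty$. It is the least nonnegative function with $\Delta w\le1-\kappa1_A$, and equality holds on $\{w>0\}$.

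The minimizer therefore lies below the radial solution and has compact support. Since $\Delta w=0$ a.e. on $\{w=0\}$ and $\kappa>1$, we get $A\subset\{w>0\}$ a.e., and (2) follows.

**Lemma 1.** *Let $A,A'\subset\mathbb R^k$ be bounded Borel sets and let $\kappa,\kappa'>1$.*

- *(a) $G_\kappa A$ is open, contains $A$ a.e., and has measure $\kappa|A|$.*
- *(b) If $A\subset A'$ a.e., then $G_\kappa A\subset G_\kappa A'$. Moreover $G_\kappa$ commutes with all similarities.*
- *(c) $G_{\kappa'}G_\kappa A=G_{\kappa\kappa'}A$.*
- *(d) $|G_\kappa A\,\triangle\,G_\kappa A'|\le\kappa|A\triangle A'|$. On subsets of a fixed ball, $1_A\mapsto w_{\kappa,A}$ is continuous from $L^1$ to the uniform norm.*
- *(e) If $A\subset B_R$ and $|B_\rho|=\kappa|A|$, then $B_{\rho-2R}\subset G_\kappa A\subset B_{\rho+2R}$.*

*Proof.* (a) It remains only to integrate (2).

(b) Let $w,w'$ solve (2) for $A,A'$. On the bounded open set $\{w>w'\}$ we have $\Delta w=1-\kappa1_A\ge\Delta w'$. By the maximum principle this set is empty. This also proves uniqueness in (2), and uniqueness gives the statement about similarities.

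(c) Put $\Omega=G_\kappa A$. The function $w_{\kappa',\Omega}$ is nonnegative and strictly superharmonic in $\Omega$, hence positive there. So $\kappa'w_{\kappa,A}+w_{\kappa',\Omega}$ has positivity set $G_{\kappa'}\Omega$. Its Laplacian is $1_{G_{\kappa'}\Omega}-\kappa\kappa'1_A$. Now use uniqueness.

(d) Both sets lie between $G_\kappa(A\cap A')$ and $G_\kappa(A\cup A')$, which gives the estimate. Continuity follows because $w$ is the convolution of the right side of (2) with the fundamental solution of $\Delta$.

(e) Suppose $|y|\ge|x|+2R$. The half-space $H=\{z:|z-y|<|z-x|\}$ does not meet $B_R$. Let $\sigma$ be the reflection in $\partial H$. On $H\cap\{w>w\circ\sigma\}$ we have $\Delta w=1\ge\Delta(w\circ\sigma)$, so this set is empty. Thus $w(y)\le w(x)$.

Consequently $y\in G_\kappa A$ implies $B_{|y|-2R}\subset G_\kappa A$, and $x\notin G_\kappa A$ implies $G_\kappa A\subset B_{|x|+2R}$. Comparing volumes proves (e). ∎

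**Proposition 2.** *The maps $T_t$ preserve measure and inclusion, and $|T_tA\triangle T_tA'|\le|A\triangle A'|$. They fix centered balls, commute with dilations and with $O(n-k)\times O(k)$, and satisfy*

$$T_sT_t=T_{s+t},\qquad T_t(A+a)=T_tA+a_t .$$

*These relations hold up to null sets. For bounded sets and finite times they hold exactly, and open sets are mapped to open sets. The map $t\mapsto1_{T_tA}$ is continuous from $[0,\infty]$ to $L^1$. If $k=n$, $A\subset B_R$ and $A^*=B_r$, then*

$$B_{r-2Re^{-t}}\subset T_tA\subset B_{r+2Re^{-t}}. \tag{3}$$

*Proof.* First let $A$ be bounded. By Lemma 1(d), $w_{\kappa,A_{x'}}(y)$ is Borel in $x'$ and continuous in $y$, so $T_tA$ is Borel.

Suppose $A$ is open and $y\in G_\kappa(A_{x'})$. By (d), $y\in G_\kappa Q$ for some compact $Q\subset A_{x'}$. All nearby slices contain $Q$, so $T_tA$ is open.

The sets $G_\kappa(A_{x'})$ increase with $\kappa$ and have measure $\kappa|A_{x'}|$. This gives continuity at finite times in each slice. Part (e) gives (3) and continuity at $t=\infty$ in each slice. Dominated convergence then gives continuity in $L^1(V)$.

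The other statements follow from Lemma 1 slice by slice. The contraction property extends them to sets of finite measure. ∎

## 3. A divergence identity

In this section $b$ has rank $m$. For $I\subset\{1,\dots,M\}$, let $b_I$ be the submatrix formed by the rows in $I$. Write

$$s^I=\prod_{i\in I}s_i,\qquad \partial_I=\prod_{i\in I}\frac{\partial}{\partial u_i}.$$

Call $I$ a *basis* if $|I|=m$ and $D_I:=|\det b_I|^2>0$. In that case $L_I=(L_i)_{i\in I}:V^m\to V^I$ is invertible. Below, $I$ runs over bases and $J$ runs over all subsets of size $m+1$.

With $S=\operatorname{diag}(s_1,\dots,s_M)$, the Cauchy–Binet formula gives

$$P(s):=\det(b^*Sb)=\sum_ID_Is^I .$$

For $p\in V^M$, define $\det(b_J,p_J)\in V$ by expansion along the last column. We write $\langle\cdot,\cdot\rangle$ for the real inner product.

**Lemma 3.** *For each $p\in V^M$, the following identity of polynomials in $s$ holds:*

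$$\sum_{j,I}D_I\,s_js^I\langle p_j,L_jL_I^{-1}p_I\rangle=P(s)\sum_js_j|p_j|^2-\sum_Js^J|\det(b_J,p_J)|^2. \tag{4}$$

*Proof.* Both sides are sums over the coordinates in an orthonormal $\mathbb F$-basis of $V$, so we may take $V=\mathbb F$. We may also assume that all $s_j>0$.

Put $y=(b^*Sb)^{-1}b^*Sp$. Let $b^{(a)}$ be $b$ with its $a$-th column replaced by $p$. By Cramer's rule and Cauchy–Binet,

$$P(s)\,y_a=\det(b^*Sb^{(a)})=\sum_Is^I\,\overline{\det b_I}\,\det b_I^{(a)}=\sum_ID_Is^I(b_I^{-1}p_I)_a .$$

This is Jacobi's formula for least squares. It shows that the left side of (4) equals $P(s)\,p^*Sby$, which is real.

Now let $(b,p)$ be the matrix $b$ with the column $p$ appended. Computing $\det\big((b,p)^*S(b,p)\big)$ by Schur complement and by Cauchy–Binet gives

$$P(s)\,(p^*Sp-p^*Sby)=\sum_Js^J|\det(b_J,p_J)|^2.$$

This is (4). ∎

We will substitute $\partial/\partial u_j$ for $s_j$ in (4). This is useful because $P(\partial)$ has a positive fundamental solution. Equivalently, $1/P$ is the Laplace transform of a positive measure. That fact is classical: it goes back to Szegő and is studied in depth by Scott and Sokal [SS].

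Fix $\delta>0$ and a smooth nondecreasing $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,\delta]$ and $\chi=1$ on $[2\delta,\infty)$. For $u\in\mathbb R^M$ put

$$\Theta(u)=\prod_j\chi(u_j),\qquad\Psi(u)=\pi^{-m}\int_{\mathbb C^m}\prod_j\chi\big(u_j-|b_j\xi|^2\big)\,d\xi .$$

We integrate over $\mathbb C^m$ even when $b$ is real.

**Lemma 4.** *The function $\Psi$ is smooth and supported in $[\delta,\infty)^M$. It satisfies $P(\partial)\Psi=\Theta$, and $\partial_E\Psi\ge0$ for every subset $E\subset\{1,\dots,M\}$.*

*Proof.* Since $b$ is injective, the integrand vanishes unless $|\xi|^2\le C|u|$. So $\Psi$ is smooth, and all its derivatives grow at most polynomially. The statement about the support is clear.

The operator $\partial_E$ differentiates each factor at most once. Since $\chi\ge0$ and $\chi'\ge0$, we get $\partial_E\Psi\ge0$.

For $s\in(0,\infty)^M$ the Laplace transforms satisfy

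$$\widehat\Psi(s)=\widehat\Theta(s)\,\pi^{-m}\int_{\mathbb C^m}e^{-\xi^*b^*Sb\,\xi}\,d\xi=\frac{\widehat\Theta(s)}{P(s)} .$$

Thus $P(\partial)\Psi$ and $\Theta$ have the same Laplace transform, so they are equal. ∎

**Proposition 5.** *Let $w_1,\dots,w_M$ be compactly supported real functions on $V$ that lie in $W^{2,p}$ for all $p<\infty$. For $x\in V^m$ put*

$$W(x)=(w_j(L_jx))_j,\qquad p_j(x)=(\nabla w_j)(L_jx),\qquad\theta_j(x)=\sum_{I\ni j}D_I\,\partial_I\Psi(W(x)).$$

*Then $0\le\theta_j\le\Theta(W)$ and $\sum_j\theta_j=m\,\Theta(W)$. Moreover*

$$\sum_j\int\theta_j\,(\Delta w_j)\circ L_j+\sum_j\int|p_j|^2\,\partial_j\Theta(W)=\sum_J\int|\det(b_J,p_J)|^2\,\partial_J\Psi(W)\ \ge\ 0. \tag{5}$$

*Proof.* By Lemma 4, the numbers $D_I\partial_I\Psi$ are nonnegative and sum to $\Theta$. Each basis has $m$ elements, so the assertions about $\theta_j$ follow.

Consider the compactly supported Sobolev vector field on $V^m$ given by

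$$X(x)=\sum_ID_I\,\partial_I\Psi(W(x))\;L_I^{-1}p_I(x).$$

Divergence is invariant under linear changes of coordinates, so

$$\operatorname{div}(L_I^{-1}p_I)=\sum_{i\in I}(\Delta w_i)\circ L_i.$$

The derivative of $w_j\circ L_j$ in the direction $v$ is $\langle p_j,L_jv\rangle$. Hence

$$\operatorname{div}X=\sum_j\theta_j\,(\Delta w_j)\circ L_j+\sum_{j,I}D_I\,\partial_j\partial_I\Psi(W)\,\langle p_j,L_jL_I^{-1}p_I\rangle .$$

Fix $x$ and take $p=p(x)$ in (4). Replace $s$ by $\partial$, apply both sides to $\Psi$, and evaluate at $W(x)$. Since $P(\partial)\Psi=\Theta$, the last sum above equals

$$\sum_j|p_j|^2\,\partial_j\Theta(W)-\sum_J|\det(b_J,p_J)|^2\,\partial_J\Psi(W).$$

Now $\int\operatorname{div}X=0$ gives (5). ∎

Two limiting cases as $\delta\to0$ illustrate the identity. If $m=1$ and $b_1=b_2=1$, then $\Psi=\min(u_1,u_2)$ on the positive quadrant, and (5) is a form of Kato's inequality. For Riesz's functional, the three weights $D_I\partial_I\Psi$ are the angles, divided by $\pi$, of the triangle with sides $\sqrt{u_1},\sqrt{u_2},\sqrt{u_3}$, whenever that triangle exists.

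## 4. Proof of Theorem A

If $b$ has rank less than $m$, a linear change of variables makes the integrand independent of some of the variables. The integral is then $0$ or $\infty$, according to whether the reduced integral vanishes. So we may assume that $b$ has rank $m$.

For each basis $I$ there is a constant $c_I$ with

$$\int_{V^m}\prod_{i\in I}g_i(L_ix)\,dx=c_I\prod_{i\in I}\int_Vg_i . \tag{6}$$

Every row belongs to a basis, and so does every pair of nonproportional rows.

For a tuple $\mathbf A=(A_j)$ of sets write

$$K(\mathbf A)=\{x:L_jx\in A_j\text{ for all }j\},\qquad\Lambda(\mathbf A)=|K(\mathbf A)|.$$

We first take $k=n$ and prove, for bounded Borel sets, that

$$\Lambda(G_\kappa\mathbf A)\ge\kappa^m\Lambda(\mathbf A). \tag{7}$$

**Step 1: proportional rows.** If $b_j=cb_i$ with $j\ne i$, delete row $j$ and replace $A_i$ by $A_i\cap c^{-1}A_j$. This leaves $\Lambda(\mathbf A)$ unchanged. Multiplication by $c$ is a similarity, so

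$$G_\kappa(A_i\cap c^{-1}A_j)\subset G_\kappa A_i\cap c^{-1}G_\kappa A_j.$$

Thus the left side of (7) does not increase. We may therefore assume that no two rows are proportional.

**Step 2: one small step.** We claim that, for $0<\varepsilon\le1$,

$$\Lambda(G_{1+\varepsilon}\mathbf A)\ge(1+m\varepsilon)\Lambda(\mathbf A)-C\varepsilon^2, \tag{8}$$

where $C$ depends only on $b$, $n$ and an upper bound for the $|A_j|$.

Apply Proposition 5 to $w_j=w_{1+\varepsilon,A_j}$, and put $\Omega_j=\{w_j>0\}$. Then

$$\Delta w_j=1_{\Omega_j\setminus A_j}-\varepsilon1_{A_j}\ \text{ a.e.},\qquad|\Omega_j\setminus A_j|=\varepsilon|A_j| .$$

The second sum in (5) tends to zero as $\delta\to0$. Indeed, by (6) its $j$-th term is at most a constant, independent of $\delta$, times

$$\int_V\chi'(w_j)|\nabla w_j|^2=-\int_V\chi(w_j)\Delta w_j\ \longrightarrow\ -\int_{\Omega_j}\Delta w_j=0 .$$

Let $\nu(x)$ be the number of indices $j$ with $L_jx\notin A_j$. Almost everywhere, the function $\sum_j\theta_j(\Delta w_j)\circ L_j$

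- equals $-m\varepsilon\,\Theta(W)$ on $K(\mathbf A)$,
- is at most $\nu$ on $K(\mathbf\Omega)\setminus K(\mathbf A)$,
- vanishes outside $K(\mathbf\Omega)$.

As $\delta\to0$ we have $\Theta(W)\to1$ on $K(\mathbf\Omega)$, and this set contains $K(\mathbf A)$ a.e. So (5) gives

$$m\varepsilon\,\Lambda(\mathbf A)\le\int_{K(\mathbf\Omega)}\nu\le\int_{K(\mathbf\Omega)}\Big(1_{\{\nu\ge1\}}+\binom\nu2\Big).$$

The first term on the right integrates to $\Lambda(\mathbf\Omega)-\Lambda(\mathbf A)$. By (6) and Step 1, the second contributes at most

$$C\sum_{i<j}|\Omega_i\setminus A_i|\,|\Omega_j\setminus A_j|\le C'\varepsilon^2.$$

This proves (8).

**Step 3: iteration.** Choose $\varepsilon$ with $(1+\varepsilon)^N=\kappa$. Apply (8) $N$ times, using Lemma 1(c). All intermediate sets have measure at most $\kappa\max_j|A_j|$, so one constant $C$ serves throughout. We obtain

$$\Lambda(G_\kappa\mathbf A)\ge(1+m\varepsilon)^N\big(\Lambda(\mathbf A)-CN\varepsilon^2\big).$$

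Letting $N\to\infty$ proves (7).

**Step 4: conclusion.** Take $\kappa=e^{nt}$. Dilating all the sets by $e^{-t}$ multiplies $\Lambda$ by $\kappa^{-m}$. So (7) says that $\Lambda(T_t\mathbf A)\ge\Lambda(\mathbf A)$.

For $k<n$, apply this in $V''$ to the slices $(A_j)_{L_jx'}$, and integrate over $x'\in(V')^m$. The semigroup property now gives monotonicity on $[0,\infty)$.

By (6) and Proposition 2, $\Lambda(T_t\mathbf A)\to\Lambda(\mathbf A^*)$ as $t\to\infty$. Monotone convergence removes the boundedness assumption. Finally, the formula $f_j^t=\int_0^\infty1_{T_t\{f_j>s\}}\,ds$ and Tonelli's theorem give the result for functions. ∎

## 5. Proof of Corollary B

By the semigroup property it suffices to compare times $0$ and $t$.

**(1)** Theorem A gives

$$\iint1_{T_t\Omega}(x)\,1_{T_t\Omega'}(y)\,1_{T_t(\Omega+\Omega')}(x+y)\,dx\,dy\ge|\Omega|\,|\Omega'| .$$

Hence $1_{T_t\Omega}*1_{T_t\Omega'}$ vanishes a.e. outside $T_t(\Omega+\Omega')$. This convolution is positive on $T_t\Omega+T_t\Omega'$, because both sets are open. The inclusion follows.

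Let $\Omega$ be convex and put $U=\Omega_t$. The open set $\frac12(U+U)$ is contained in $U$ a.e., hence is contained in $\overline U$. So $\overline U$ is convex. Near an interior point $z$ of $\overline U$, both $U$ and $2z-U$ are open and dense, so they meet. Thus $\operatorname{int}\overline U\subset\frac12(U+U)$, and $|\overline U\setminus U|=0$.

**(2)** For $\alpha,\beta\ge0$ and $p\ge1$,

$$|\alpha-\beta|^p=\alpha^p+\beta^p-\iint1_{\{s<\alpha\}}1_{\{s'<\beta\}}\,d\mu_p(s,s').$$

Here $\mu_p$ is a positive measure on $(0,\infty)^2$. It has density $p(p-1)|s-s'|^{p-2}$ if $p>1$, and it is $2\,ds$ on the diagonal if $p=1$.

Centered balls are fixed by $T_t$, and $\|f^t\|_p=\|f\|_p$. So Theorem A shows that

$$\rho^{-n-p}\iint_{|x-y|<\rho}|f^t(x)-f^t(y)|^p\,dx\,dy$$

is nonincreasing in $t$. For any function $g\in L^p$ in place of $f^t$, this expression tends to $c_{n,p}\|\nabla g\|_p^p$ as $\rho\to0$ [BBM, D]. The limit is read as the total variation when $p=1$, and as $+\infty$ when $g$ is outside $W^{1,p}$, respectively $BV$. This proves (2).

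**(3)** If $U+B_\rho\subset\Omega$, Proposition 2 gives $T_tU+B_{e^{-t}\rho}\subset\Omega_t$. Hence

$$U\Subset\Omega\quad\Longrightarrow\quad T_tU\Subset\Omega_t. \tag{9}$$

If $0\le f\in C_c^\infty(\Omega)$, it follows that $f^t\in H_0^1(\Omega_t)$. The function $f^t$ has the same $L^1$ and $L^2$ norms as $f$, and no larger Dirichlet integral. The variational principles give the claims about the eigenvalue and the torsional rigidity.

The heat trace of $\Omega$ is the measure of the set of Brownian loops of a given duration that stay in $\Omega$. Let $U\Subset\Omega$ be open. The measure of the loops that lie in $U$ at $2^N$ equally spaced times is a functional $\Lambda$ of centered Gaussians and copies of $1_U$. By Theorem A it does not decrease when $U$ is replaced by $\overline{T_tU}$. Let $N\to\infty$, use (9), and let $U$ increase to $\Omega$.

**(4)** For open $U\Subset\Omega$, let $\operatorname{cap}(\overline U,\Omega)$ be the infimum of $\int|\nabla f|^2$ over $f\in H_0^1(\Omega)$ equal to $1$ near $\overline U$. It suffices to use $f\in C_c^\infty(\Omega)$ with $0\le f\le1$. By part (2) and (9),

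$$\operatorname{cap}(\overline{T_tU},\Omega_t)\le\operatorname{cap}(\overline U,\Omega).$$

The Newtonian capacity of $\overline U$ is $\lim_{R\to\infty}\operatorname{cap}(\overline U,B_R)$. In the plane we have the standard formulas

$$-\log\operatorname{Cap}\overline U=\lim_{R\to\infty}\Big(\frac{2\pi}{\operatorname{cap}(\overline U,B_R)}-\log R\Big),$$

$$\log r(\Omega,a)=\lim_{\rho\to0}\Big(\frac{2\pi}{\operatorname{cap}(a+\overline{B_\rho},\Omega)}+\log\rho\Big).$$

Since $T_t(a+B_\rho)=a_t+B_\rho$, part (4) follows. ∎

## 6. Proof of Theorem C

Put $N=2m$. Let $B$ be the closed unit ball of $\mathbb C^m$, so that $|B|=\pi^m/m!$. Integrals over $\mathbb S=\partial B$ are taken with respect to the uniform probability measure. For $v\in\mathbb S$ put

$$\ell_v(x)=\sum_ax_a\overline{v_a},\qquad r(v)=(|\ell_vK|/\pi)^{1/2}.$$

We must prove that $|K|\int_{\mathbb S}r^{-N}\le|B|$. In this section $T_t$ is the flow on $\mathbb C$, with $k=n=2$.

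### The inequality

For $0\le t\le\infty$ we have

$$\big|\{x:\ \ell_v(x)\in\overline{T_t(\ell_vK)}\text{ for all }v\in\mathbb S\}\big|\ge|K|. \tag{10}$$

Indeed, by Lindelöf's theorem this intersection of closed sets equals a countable subintersection. We may assume that its first $m$ vectors $v$ form a basis. Each finite subintersection containing these has finite volume, and that volume is at least $|K|$ by Theorem A. Passing to the limit gives (10).

For $t=\infty$, the set in (10) is the origin-symmetric convex body

$$K^\sharp=\{x:|\ell_v(x)|\le r(v)\text{ for all }v\in\mathbb S\}.$$

Its support function satisfies $h_{K^\sharp}\le r$. The Blaschke–Santaló inequality [Sch] states that $|Q|\int_{\mathbb S}h_Q^{-N}\le|B|$ for origin-symmetric convex bodies $Q$, with equality exactly for ellipsoids. Therefore

$$|K|\int_{\mathbb S}r^{-N}\le|K^\sharp|\int_{\mathbb S}h_{K^\sharp}^{-N}\le|B| .$$

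For a centered complex ellipsoid we have $K^\sharp=K$ and $r=h_K$, so equality holds.

Conversely, suppose that equality holds for a convex $K$. Then $K^\sharp$ is an ellipsoid. It is invariant under multiplication by $e^{i\theta}$, so it is a complex ellipsoid. Also $|K|=|K^\sharp|$, and $r=h_{K^\sharp}$ by continuity. Thus $|\ell K|=|\ell K^\sharp|$ for every complex linear functional $\ell$. After a complex linear map we may assume that

$$|K|=|B|,\qquad|\ell_vK|=\pi\quad\text{for all }v\in\mathbb S. \tag{11}$$

It remains to show that (11) forces $K$ to be a translate of $B$. We do this by expanding (10) to second order as $t\to\infty$.

### Planar domains with small moments

The *moments* of a planar set $A$ are the numbers $\pi^{-1}\int_Az^j$, $j\ge0$. We use Novikov's uniqueness theorem [N]: two bounded convex domains that contain the origin and have the same moments coincide.

Let $\mathcal W$ be the Banach algebra of series $\sum_{j\in\mathbb Z}c_j\zeta^j$ on the unit circle, with norm $\sum(1+|j|)^2|c_j|$. For a complex sequence $\mu=(\mu_j)_{j\ge1}$ put $\|\mu\|=\sum5^j|\mu_j|$.

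**Lemma 6.** *For small $\|\mu\|$ there is a function*

$$f_\mu=a_0\zeta+\sum_{j\ge1}a_j\zeta^{j+1}\in\mathcal W,\qquad a_0>0,$$

*that maps the unit disc conformally onto a convex domain with moments $1,\mu_1,\mu_2,\dots$. It depends smoothly on $\mu$, and*

$$f_\mu=\zeta+\sum_{j\ge1}\overline{\mu_j}\,\zeta^{j+1}+O(\|\mu\|^2)\quad\text{in }\mathcal W.$$

*Proof.* Put $C_\mu(z)=z^{-1}+\sum_j\mu_jz^{-j-1}$, and let $\Pi$ be the projection of $\mathcal W$ onto negative powers. For $f$ of the stated form, with $a_0$ real, define

$$F(f,\mu)=\Pi(\bar f-C_\mu\circ f)\quad\text{modulo }i\mathbb R\zeta^{-1}.$$

Since $\|\zeta^{-1}\|=4<5$, this is a smooth map of real Banach spaces near $(\zeta,0)$, and it vanishes there. Its derivative at that point is

$$(\dot f,\dot\mu)\longmapsto2\dot a_0\zeta^{-1}+\sum_{j\ge1}(\overline{\dot a_j}-\dot\mu_j)\zeta^{-j-1}.$$

This is an isomorphism in $\dot f$. The implicit function theorem gives $f=f_\mu$ with $F(f,\mu)=0$ and with the stated expansion. The map $f$ is $C^2$-close to the identity on the closed disc, so it is univalent and its image $D$ is convex.

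The equation $F=0$ says that $\bar f-C_\mu\circ f$ equals $ic\zeta^{-1}$ plus a function holomorphic in the disc, for some real $c$. Multiply by $f'$ and integrate over the unit circle. This gives $|D|/\pi-1=ica_0$. Hence $c=0$ and $|D|=\pi$. Multiplying by $f^jf'$ instead gives

$$\frac1\pi\int_Dz^j=\frac1{2\pi i}\oint_{\partial D}\bar zz^j\,dz=\frac1{2\pi i}\oint_{\partial D}C_\mu(z)z^j\,dz=\mu_j .\qquad∎$$

### The equality case

Assume (11). Let $A_v=\ell_v(\operatorname{int}K)$, and let $\alpha_j(v)$ be its moments. They are continuous in $v$ and satisfy

$$|\alpha_j|\le R^j,\qquad\alpha_j(e^{i\theta}v)=e^{-ij\theta}\alpha_j(v)$$

for some constant $R$. Translating $K$ by $a$ adds $\langle a,v\rangle$ to $\operatorname{Re}\alpha_1(v)$. So we may assume that $\operatorname{Re}\alpha_1$ is orthogonal to all linear functions on $\mathbb S$.

If $\alpha_j\equiv0$ for all $j\ge1$, Novikov's theorem shows that every $A_v$ is the unit disc. Then $h_K\equiv1$ and $K=B$.

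Otherwise, let $q\ge1$ be the least index with $\alpha_q\not\equiv0$. Put

$$\eta=\operatorname{Re}\alpha_q\not\equiv0,\qquad\varepsilon=e^{-qt},\qquad h_t(v)=\sup\{\operatorname{Re}z:z\in T_tA_v\}.$$

We will derive a contradiction. All error terms below are uniform on $\mathbb S$ as $t\to\infty$.

*Expansion of $h_t$.* Testing (2) against $z^j$ shows that $T_tA_v$ has moments $\mu_j=e^{-jt}\alpha_j(v)$. This set is convex up to a null set by Corollary B(1). By (3) it contains the origin for large $t$. Novikov's theorem therefore identifies its closure with the image of the closed disc under $f=f_\mu$. By Lemma 6,

$$f=\zeta+\varepsilon\,\overline{\alpha_q(v)}\,\zeta^{q+1}+o(\varepsilon)\quad\text{in }\mathcal W.$$

In particular $h_t$ is continuous, and

$$h_t=1+\varepsilon\eta+o(\varepsilon). \tag{12}$$

The area formula $1=a_0^2+\sum_{j\ge1}(j+1)|a_j|^2$ gives

$$a_0=1-\tfrac12(q+1)\varepsilon^2|\alpha_q|^2+o(\varepsilon^2).$$

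Write $f'=a_0+g$, where $g$ has mean zero on the circle. Then $|f'|=a_0+\operatorname{Re}g+\frac12(\operatorname{Im}g)^2+O(\varepsilon^3)$. By Cauchy's perimeter formula,

$$\frac1{2\pi}\int_0^{2\pi}h_t(e^{i\theta}v)\,d\theta=\frac1{2\pi}\int_0^{2\pi}|f'(e^{i\theta})|\,d\theta=1+\frac{q^2-1}4\,\varepsilon^2|\alpha_q(v)|^2+o(\varepsilon^2).$$

The mean of $\eta^2$ over the circle $\{e^{i\theta}v\}$ is $|\alpha_q(v)|^2/2$. Hence

$$\int_{\mathbb S}(h_t-1)=\frac{q^2-1}2\,\varepsilon^2\int_{\mathbb S}\eta^2+o(\varepsilon^2). \tag{13}$$

*Expansion of the volume.* Let $\rho$ be the radial function of the convex body

$$\{x:\langle x,v\rangle\le h_t(v)\text{ for all }v\in\mathbb S\}.$$

This body contains the set in (10), so $\int_{\mathbb S}\rho^N\ge1$.

Fix $\varphi\in C^\infty(\mathbb S)$, and let $\Phi$ be the time-$\varepsilon$ flow of $-\nabla\varphi$ on $\mathbb S$. Then

$$\rho(u)\le\frac{h_t(\Phi u)}{\langle u,\Phi u\rangle},\qquad\langle u,\Phi u\rangle=1-\tfrac12\varepsilon^2|\nabla\varphi|^2+O(\varepsilon^3).$$

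By (12),

$$\rho^N\le1+N(h_t\circ\Phi-1)+\tfrac N2\varepsilon^2\big((N-1)\eta^2+|\nabla\varphi|^2\big)+o(\varepsilon^2).$$

The Jacobian of $\Phi^{-1}$ is $1+\varepsilon\Delta_{\mathbb S}\varphi+O(\varepsilon^2)$. Integrate the last inequality, use (12) and (13), divide by $N\varepsilon^2/2$, and let $t\to\infty$. We obtain

$$0\le\int_{\mathbb S}\big((q^2+N-2)\eta^2+2\eta\,\Delta_{\mathbb S}\varphi+|\nabla\varphi|^2\big).$$

Let $\eta=\sum_l\eta_l$ be the expansion in spherical harmonics, and take its partial sums for $\varphi$. This yields

$$\sum_ll(l+N-2)\|\eta_l\|_2^2\le(q^2+N-2)\sum_l\|\eta_l\|_2^2. \tag{14}$$

On each circle $\{e^{i\theta}v\}$, the function $\eta$ has only the frequencies $\pm q$. It is therefore orthogonal to all polynomials of degree less than $q$. If $q=1$, it is also orthogonal to linear functions by our normalization. Hence $\eta_l=0$ unless $l\ge\max(q,2)$.

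For such $l$ we have $l(l+N-2)>q^2+N-2$, since $N\ge4$. So (14) forces $\eta=0$. This contradiction completes the proof of Theorem C. ∎

## 7. Remaining questions

The flow is continuous in measure. As with the flows of Solynin and Brock, eigenvalues and perimeter can jump when a crack closes. We do not address the question in [Bu] of finding a $\gamma$-continuous path for every open set.

Lemma 4 uses the fact that $1/\det$ is a Gaussian integral over $\mathbb C^m$. Over the quaternions the Gaussian integral gives $1/\det^2$, so our proof does not cover quaternionic coefficients. The conjecture of [SW] over the quaternions, and for complex subspaces of dimension at least two, is not settled here.
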